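# Diameter in Õ(mn^{1−1/d}) time for graphs of distance VC-dimension d

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duraj, Konieczny and Potępa decide whether a graph of distance VC-dimension $d$ has diameter at most $k$ in time $\tilde O(k\,mn^{1-1/d})$. The best known bound independent of $k$ is $\tilde O(mn^{1-1/(2d)})$, due to Chan, Chang, Gao, Kisfaludi-Bak, Le and Zheng. We remove the factor $k$ with no loss in the exponent. In time $\tilde O(mn^{1-1/d})$ we compute the diameter, all eccentricities, the Wiener index and an exact distance oracle. For intersection graphs of axis-aligned unit squares, the same problems take time $\tilde O(n^{7/4})$.

## 1. Introduction

Throughout, $G=(V,E)$ is a connected, undirected, unweighted graph with $n\ge2$ vertices and $m$ edges. For $X\subseteq V$, let $N^r[X]$ be the set of vertices within distance $r$ of $X$, and let $N[X]=N^1[X]$. A *ball* is a set $N^r[s]$ with $s\in V$ and integer $r\ge0$. The *distance VC-dimension* of $G$ is the VC-dimension of its family of balls. The notation $\tilde O$ hides a factor $O(\log^c n)$ for an absolute constant $c$.

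### Previous results

Ducoffe, Habib and Viennot [DHV22] introduced distance VC-dimension as a tool for computing the diameter. Duraj, Konieczny and Potępa [DKP24] decide whether the diameter is at most $k$ in time $\tilde O(k\,mn^{1-1/d})$, and in time $\tilde O(k\,n^{7/4})$ for unit-square graphs.

Chan et al. [CCG+25] removed the dependence on $k$ at the price of halving the saving in the exponent. They obtain:

- diameter and eccentricities in time $\tilde O(mn^{1-1/(2d)})$, which is $\tilde O(n^{2-1/(2h-2)})$ for $K_h$-minor-free graphs;
- an exact distance oracle with construction time $\tilde O(mn^{1-1/(4d+1)})$, size $\tilde O(n^{2-1/(4d+1)})$ and query time $\tilde O(1)$;
- for unit-square graphs, diameter and eccentricities in time $n^{15/8+o(1)}$, and an oracle in time $n^{31/16+o(1)}$.

Their $d$ is the *generalized* distance VC-dimension, which is at least the distance VC-dimension.

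Later work concerns other regimes. Zheng [Zhe26] treats real-weighted digraphs with sublinear separators. Zheng and Prigan [ZP26] reach $\tilde O(n^{3/2})$ for planar graphs. Geometric intersection graphs of constant diameter are studied in [CCG+26]. We claim no improvement for weighted or planar graphs, or for computing a diameter that is constant.

### New results

**Theorem 1.** *Let $G$ have distance VC-dimension at most $d$, where $d\ge2$. There is a Las Vegas algorithm that computes*

1. *the diameter and all eccentricities,*
2. *an exact distance oracle with query time $\tilde O(1)$, and*
3. *the Wiener index (the sum of all pairwise distances),*

*in time $\tilde O(mn^{1-1/d})$ with high probability.*

For fixed $h\ge3$, a $K_h$-minor-free graph has $O(n)$ edges and distance VC-dimension at most $h-1$ [CEV07, BT15]. For such graphs the time is therefore $\tilde O(n^{2-1/(h-1)})$.

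**Theorem 2.** *Let $G$ be the intersection graph of $n$ given axis-aligned unit squares. A Monte Carlo algorithm solves the same three problems in time $\tilde O(n^{7/4})$, and is correct with high probability.*

### Idea of the proof

We run breadth-first search (BFS) from every vertex and memoize its local behaviour, in the spirit of Gosper's Hashlife [Gos84]. The state of a search on a block $Y$ at time $T+\sigma$ is determined by its state on $N^\sigma[Y]$ at time $T$. If the latter set has total degree at most $p$, then it has at most $(p+1)^d$ possible states. For $p$ slightly below $n^{1/d}$, this is less than the number of searches.

We give each vertex the longest time step for which its relevant neighbourhood stays this small. The front of a search then passes each vertex in $\tilde O(1)$ steps, and a whole search consists of $\tilde O(m/p)$ table look-ups. Two further ingredients are needed. States must be passed between blocks without being read, which is done by Lemma 5. The table entries must also be computed cheaply, which is done by recursion.

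Enumerating the restrictions of balls to small clusters appears, in combination with separators, in [LW24]. Low-diameter clustering was brought to this problem in [CCG+25].

## 2. Tools

A *trace* on $D\subseteq V$ is a set $B\cap D$ where $B$ is a ball of $G$. By the Sauer–Shelah lemma [Sau72, She72],

$$\text{there are at most }(|D|+1)^d\text{ traces on }D. \tag{1}$$

This is our only use of the VC-dimension.

Give each vertex the weight $w(v)=\deg_G(v)\ge1$, and write $w(D)=\sum_{v\in D}w(v)$. Except in Lemma 6, we access edges only through the following evident fact.

**(BFS)** For $U\subseteq V$, after $\tilde O(w(U))$ preprocessing, a BFS in $G[U]$ takes time $\tilde O(\text{weight of the vertices reached})$. It may have a depth limit, and several sources with integer start times. A single-source BFS that is stopped as soon as the weight reached exceeds $p$ takes time $\tilde O(1+p)$.

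### 2.1 Sparse partitions

Sparse partitions were introduced in [JLN+05]. The construction below is the random-shift clustering of [MPX13], as analysed by Filtser [Fil20]. We include a proof to account for the running time.

**Lemma 3.** *There is an integer $L=O(\log n)$ with the following property. For $H=G[U]$ and an integer $1\le r\le n^{O(1)}$, one can compute in expected time $\tilde O(w(U))$ a partition of $U$ such that*

- *any two vertices of a part are at $H$-distance at most $Lr$, and*
- *every ball of $H$ of radius $r$ meets at most $L$ parts.*

We call this an *$r$-partition* of $H$.

*Proof.* Draw independent integers $\xi_u\ge0$ with $\Pr[\xi_u\ge j]=(1-\frac1{4r})^j$. Assign each $v$ to a vertex $u$ maximizing $\xi_u-\mathrm{dist}_H(u,v)$. This is one BFS with start times. Since $u=v$ is a candidate, the chosen $u$ has $\mathrm{dist}_H(u,v)\le\xi_u$. So the first property holds if $\max_u\xi_u\le Lr/2$, which fails with probability at most $ne^{-L/8}$.

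Fix $x$ and put $f(u)=\xi_u-\mathrm{dist}_H(u,x)$. If the part of $u$ meets $N_H^r[x]$, then $f(u)\ge\max f-2r$. We may assume that the component of $x$ has more than $L$ vertices. Rank them by $f$, breaking ties by index. Condition on the set of the top $L$ vertices, and on the identity and value $\varphi$ of the next one.

The variables $\xi_u$ of the top $L$ vertices are now independent, each conditioned on being at least some threshold $j_u\ge\max(0,\varphi+\mathrm{dist}_H(u,x))$. If more than $L$ parts meet $N_H^r[x]$, then $\varphi\ge\max f-2r$, so all these variables satisfy $\xi_u\le j_u+2r$. By memorylessness, this has probability at most $(\frac{2r+1}{4r})^L\le(3/4)^L$.

For a suitable $L=O(\log n)$, a trial thus succeeds with probability at least $1/2$. To verify it, check $\max_u\xi_u$ and run a BFS of depth $r$ from each part, aborting if a vertex is reached $L+1$ times. Repeat until a trial succeeds. ∎

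### 2.2 A random order

Shuffle a list containing $w(v)$ copies of every vertex $v$, and keep the first copy of each. Call the resulting order $\prec$. Its restriction to any fixed set $D$ is distributed as weighted sampling without replacement from $D$.

We view subsets of $D$ as binary strings in this order, and write $\mathrm{lcp}$ for the length of their longest common prefix. The next lemma is an online version of the low-difference orders of [DKP24], which build on [CW89].

**Lemma 4.** *Let $D\neq\emptyset$ be chosen independently of $\prec$. There is a random variable $\Gamma_D$ with expectation $O(\log n)$ for which the following holds. Let $X_1,\dots,X_t$ be any distinct traces on $D$. For $j\ge2$, let $\ell_j=\max_{i<j}\mathrm{lcp}(X_i,X_j)$, and let $X'_j$ be an earlier trace with $\mathrm{lcp}(X'_j,X_j)\ge\ell_j/2$. Then*

$$\sum_{j=2}^t w(X_j\triangle X_j')\le4\,\Gamma_D\,w(D)\,t^{1-1/d}.$$

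*Proof.* Let $\Gamma_D$ be the maximum of $(\mathrm{lcp}(X,X')+2)\,w(X\triangle X')/w(D)$ over pairs of distinct traces on $D$, or $0$ if there is no such pair. A pair with $\varepsilon=w(X\triangle X')/w(D)$ has $\Pr[\mathrm{lcp}\ge\ell]\le(1-\varepsilon)^\ell$. There are at most $n^2$ balls, so $\Pr[\Gamma_D\ge x+2]\le n^4e^{-x}$. Hence $\mathbb E\,\Gamma_D=O(\log n)$.

The sets $X_j$ with $\ell_j\le\ell$ differ pairwise on the first $\ell+1$ elements of $D$. By (1), there are at most $(\ell+2)^d$ of them. So the $i$-th smallest of the numbers $\ell_j+2$ is at least $i^{1/d}$. Finally, $w(X_j\triangle X_j')\le2\Gamma_Dw(D)/(\ell_j+2)$, and $\sum_{i\le t}i^{-1/d}\le2t^{1-1/d}$ for $d\ge2$. ∎

Every set $D$ to which we apply the lemma is constructed without reference to $\prec$. The bound holds for all sequences of traces simultaneously, so the traces may be chosen adaptively.

### 2.3 Handles and converters

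To represent subsets of a set $F$, called a *frame*, fix a balanced binary tree whose leaves are the elements of $F$ in the order $\prec$. A subset is a copy of this tree with leaves labelled 0 or 1. Nodes are immutable. A deterministic dictionary ensures that identically labelled subtrees at the same position are the same node. The root is the *handle* of the subset.

Within a frame, equal sets have equal handles. In time $\tilde O(1)$ we can test membership, find the $\prec$-first difference of two sets, or toggle one element by path copying. We can list $X\triangle X'$ in time $\tilde O(1+|X\triangle X'|)$. Creating a frame, or the handle of an explicit subset, takes time $\tilde O(|F|)$.

**Lemma 5 (converter).** *Let $F_1,\dots,F_a$ be disjoint frames and $F'_1,\dots,F'_b$ further frames, all contained in a set $S$. Suppose that no vertex lies in more than $\kappa\ge1$ of the $F'_j$. Fix a nonempty "mask" $A\subseteq\bigcup_iF_i$.*

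*There is an online structure that, given the handles of $B\cap A\cap F_i$ ($1\le i\le a$) for some ball $B$, returns the handles of $B\cap A\cap F'_j$ ($1\le j\le b$). Its construction and any $t\ge1$ calls take expected time*

$$\tilde O\big(t(a+b)+\kappa\,w(S)\,t^{1-1/d}\big).$$

*Proof.* An input represents the trace $X=B\cap A$. The first difference of two inputs is the earliest of their first differences in the $a$ frames, so it can be found in time $\tilde O(a)$. Keep the distinct past inputs, with their outputs, in a balanced search tree ordered lexicographically. A repeated input is answered from this tree.

If $X$ is new, one of its two neighbours in the tree, say $X'$, has the longest common prefix with $X$ among all past inputs. List $X\triangle X'$ frame by frame. Copy the $b$ output handles of $X'$, and toggle each listed vertex in the at most $\kappa$ output frames containing it. Lemma 4 bounds the total size of these differences. The first call starts from the empty set instead, and makes at most $\kappa|S|$ toggles. ∎

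**Lemma 6 (one step).** *For $Z\neq\emptyset$, there is an online structure that maps the handle of a trace $B\cap N[Z]$ to the handle of $N[B]\cap Z$. Its construction and any $t\ge1$ calls take expected time $\tilde O(t+w(N[Z])\,t^{1-1/d})$.*

*Proof.* Proceed as in Lemma 5. With each input $X$, also store the counters $|N[z]\cap X|$, $z\in Z$, in a persistent array. Toggling an input vertex $u$ changes at most $\deg(u)+1\le2w(u)$ counters. Toggle $z$ in the output whenever its counter changes between zero and nonzero. Lemma 4 bounds the total cost. ∎

## 3. Advancing a ball by many steps

**Proposition 7.** *Let $Z\neq\emptyset$, let $\tau\le2n$ be a power of two, and let $q\ge1$ be real. Put $U=N^\tau[Z]$ and $W=w(U)$. There is an online structure $M(Z,\tau,q)$, called a module, that maps the handle of a trace $B\cap U$ to the handle of $N^\tau[B]\cap Z$.*

*If it receives at most $q^d$ distinct inputs, then its construction and the processing of these inputs take total expected time $\tilde O(Wq^{d-1})$. Each repeated input takes time $\tilde O(1)$.*

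Repeated inputs are answered from a table indexed by handles, and this look-up is charged to the caller. By (1), we may replace $q$ by $\min(q,W+1)$. Set

$$\lambda=2L+2,\qquad\Lambda=10L\lambda+2,\qquad\gamma=3L^2(\Lambda+2),\qquad K=4\gamma,\qquad p=q/K.$$

The first four quantities are $\tilde O(1)$ and are the same for all modules. Note that $W/p\ge1$. Let $H=G[U]$, which may be disconnected. Neighbourhoods without a subscript are taken in $G$.

### 3.1 Scales

The *scale* $\delta(v)$ of $v\in U$ is the largest power of two $\delta\in[2,\tau]$ with $w(N_H^{\lambda\delta}[v])\le p$. If there is none, put $\delta(v)=1$. The scales have three properties.

- **(S1)** If $\delta(v)\ge2$, then $w(N_H^{\lambda\delta(v)}[v])\le p$.
- **(S2)** If $\delta(v)<\tau$, then $w(N_H^{2\lambda\delta(v)}[v])>p$.
- **(S3)** If $\mathrm{dist}_H(u,v)\le2\delta(v)$, then $\delta(v)/2\le\delta(u)\le2\delta(v)$.

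The first two hold by definition. For (S3), recall that $\lambda\ge4$. If $\delta(u)\ge4\delta(v)$, then $N_H^{2\lambda\delta(v)}[v]\subseteq N_H^{\lambda\delta(u)}[u]$. If $\delta(u)\le\delta(v)/4$, then $N_H^{2\lambda\delta(u)}[u]\subseteq N_H^{\lambda\delta(v)}[v]$. Either inclusion contradicts (S1) and (S2).

### 3.2 Regions and channels

Let $V_\delta$ be the set of vertices of scale $\delta$. For each $\delta<\tau$, take a $10\lambda\delta$-partition of $H$. The nonempty intersections of its parts with $V_\delta$ are the *regions* of scale $\delta$. The set $V_\tau$, if nonempty, is a single region. The regions partition $U$.

For a region $R$ of scale $\delta=\delta(R)$, put $R^+=N_H^{2\delta}[R]$. By Lemma 3,

$$\text{if }\delta<\tau,\text{ then }\mathrm{dist}_G(u,v)\le\Lambda\delta\text{ for all }u\in R^+,\ v\in R. \tag{2}$$

For regions $R'$ and $R$, the set $R'\cap R^+$, if nonempty, is the *channel from $R'$ to $R$*. Each channel is a frame. The channels into $R$ partition $R^+$. The *self-channel*, from $R$ to $R$, is $R$ itself.

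**Claim 8.** *Every vertex lies in at most $3L$ sets $R^+$, and hence in at most $3L$ channels. The number of channels, and hence of regions, is $\tilde O(W/p)$.*

*Proof.* If $u\in R^+$, then (S3) leaves three possibilities for $\delta(R)$, and $R$ meets $N_H^{2\delta(R)}[u]$. At most $L$ regions of each scale do so.

Fix $\delta<\tau$. Let $J$ be a maximal subset of $V_\delta$ with pairwise $H$-distances greater than $4\lambda\delta$. The sets $N_H^{2\lambda\delta}[x]$, $x\in J$, are disjoint, so $|J|\le W/p$ by (S2).

Consider a channel from $R'$ to a region $R$ of scale $\delta$. There are $u\in R'$ and $v\in R$ at $H$-distance at most $2\delta$, and $v$ is within $4\lambda\delta$ of some $x\in J$. So both regions meet $N_H^{5\lambda\delta}[x]$. This ball meets at most $L$ regions of each of the scales $\delta/2,\delta,2\delta$. By (S3), each $x$ thus accounts for at most $3L^2$ channels.

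Sum over the $O(\log n)$ scales below $\tau$. Because of the self-channels, this also bounds the number of regions other than $V_\tau$. Finally, each region has at most one channel into $V_\tau$. ∎

### 3.3 Messages and steps

Let the input be $B\cap U$. For $0\le T\le\tau$, define

$$X_T=N^T[B],\qquad U_T=N^{\tau-T}[Z].$$

Each $X_T$ is a ball of $G$. The sets $U_T$ shrink from $U_0=U$ to $U_\tau=Z$, and $X_T\cap U_T$ is determined by the input.

Let $I$ be a channel leaving $R$, and let $T\in[0,\tau]$ be a multiple of $\delta(R)$. The *message* on $I$ at time $T$ is the handle of

$$X_T\cap U_T\cap I.$$

An initial converter, with mask $U$, produces all messages at time 0 from the input. A final converter, with mask $Z$, produces the output from the self-channel messages at time $\tau$.

A *step* is a pair $(R,T)$, where $T\le\tau$ is a positive multiple of $\delta=\delta(R)$. Its task is to compute the messages leaving $R$ at time $T$. Put $\sigma=\delta$ if $T/\delta$ is odd, and $\sigma=2\delta$ otherwise. Then $T-\sigma$ is a nonnegative multiple of $2\delta$. By (S3), every channel into $R$ has a message at time $T-\sigma$.

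Define

$$A=R^+\cap U_{T-\sigma},\qquad Y=R\cap U_T.$$

The incoming messages at time $T-\sigma$ together represent the trace $X_{T-\sigma}\cap A$. Every path in $G$ of length at most $\sigma$ that starts in $Y$ stays in $U_{T-\sigma}\subseteq U$. Therefore

$$N^\sigma[Y']=N_H^\sigma[Y']\subseteq A\qquad\text{for all }Y'\subseteq Y. \tag{3}$$

Let $z_R=\mathrm{dist}_G(R,Z)$. We distinguish three kinds of steps of $R$.

- If $T>\tau-z_R$, then $Y=\emptyset$. The step is *void*, and its messages are empty.
- If $T\le\tau-z_R-\Lambda\delta$, then $\delta<\tau$, and (2) gives $R^+\subseteq U_T$. So $A=R^+$ and $Y=R$.
- At most $\Lambda$ steps remain.

The non-void steps of $R$ thus give at most $\Lambda+2$ different triples $(\sigma,A,Y)$. These triples do not depend on the input. For each one we build a *station*, which executes all steps with that triple, for all inputs.

### 3.4 Stations

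First suppose $\delta\ge2$. Use a $2\delta$-partition of $H$, computed once for each scale. To each part $Q$ meeting $Y$, assign the size $w(N^\sigma[Y\cap Q])$.

For any $v\in Y\cap Q$, (3) gives $N^\sigma[Y\cap Q]\subseteq N_H^{\lambda\delta}[v]$. So each size is at most $p$, by (S1). The sets $N^\sigma[Y\cap Q]$ lie in $R^+$, and each vertex is in at most $L$ of them. So the sizes sum to at most $L\,w(R^+)$.

Pack the sets $Y\cap Q$ greedily into bins of capacity $p$. This partitions $Y$ into *blocks* $Y_1,\dots,Y_b$ with

$$w(N^\sigma[Y_i])\le p,\qquad b\le1+\frac{2L\,w(R^+)}p,\qquad\sum_iw(N^\sigma[Y_i])\le L\,w(R^+). \tag{4}$$

Each vertex lies in at most $L$ of the sets $N^\sigma[Y_i]$. The station has three stages.

1. A converter with mask $A$ turns the incoming messages into the handles of $X_{T-\sigma}\cap N^\sigma[Y_i]$. Here $S=R^+$ and $\kappa=L$.
2. For each $i$, a *child module* $M(Y_i,\sigma,2p)$ returns the handle of $X_T\cap Y_i$.
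3. A converter with mask $Y$ turns these handles into the outgoing messages. Here $S=R$ and $\kappa=3L$.

The children satisfy the hypothesis of Proposition 7. Indeed, (4) implies $p\ge1$, and by (1) a child receives at most $(p+1)^d\le(2p)^d$ distinct inputs, however often it is called.

If $\delta=1$, use the single block $Y_1=Y$ and replace the child by structures from Lemma 6. For $\sigma=1$, use the structure for $Y$. For $\sigma=2$, use the structure for $N[Y]$ followed by the one for $Y$.

In all cases, every structure receives only traces of balls of $G$ on one fixed set, as required.

### 3.5 Only a few steps are executed

Fix an input. The *wake time* $e(R)$ is the first time at which a channel into $R$ has a nonempty message, or $\infty$ if there is none. Let $\delta=\delta(R)$.

- **(W1)** If $(R,T)$ is a step with $T\le e(R)$, then its messages are empty.
- **(W2)** If $e(R)+\Lambda\delta\le T\le\tau$, then $R\subseteq X_T$.

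For (W1), a vertex of $X_T\cap Y$ would, by (3), give a vertex of $X_{T-\sigma}\cap A$. This would force $e(R)\le T-\sigma$. For (W2), the hypothesis implies $\delta<\tau$. Since $X_{e(R)}$ meets $R^+$, the claim follows from (2).

In case (W2), the message on an outgoing channel $I$ is $Y\cap I$. We precompute these handles for every station. We then execute only the non-void steps $(R,T)$ in the *window*

$$e(R)<T\le e(R)+(\Lambda+2)\delta.$$

There are at most $\Lambda+2$ such steps per region.

The wake times are discovered during the computation. Keep scheduled steps in a priority queue ordered by $T$. When the initial converter or an executed step first produces a nonempty message into a region, record that region's wake time and schedule its window.

No wake time is missed. Suppose that a skipped step $(R',T)$ has a nonempty message on a channel $I$. By (W1), the step lies after the window of $R'$. Let $T'<T$ be the least multiple of $\delta(R')$ that is at least $e(R')+\Lambda\delta(R')$. It lies in the window. By (W2), its message on $I$ is $U_{T'}\cap I\supseteq U_T\cap I\neq\emptyset$. Thus the first nonempty message on any channel occurs at time 0 or at a non-void step inside a window.

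By induction on $T$, once time $T$ has been processed, all wake times up to $T$ are known. Every message up to time $T$ is then available in time $\tilde O(1)$, since it is stored, known to be empty, or precomputed. A step uses only messages from strictly earlier times. This proves that the module is correct.

### 3.6 Running time

We first bound the cost outside the children. By Claim 8, $\sum_Rw(R^+)\le3LW$.

*Construction.* One truncated BFS per vertex finds all scales in time $\tilde O(W(1+p))$. This is $\tilde O(Wq^{d-1})$ because $d\ge2$. The partitions, regions and channels take expected time $\tilde O(W)$. Each station of $R$ takes time $\tilde O(w(R^+))$, for a total of $\tilde O(W)$.

*Per-call terms.* These comprise scheduling, look-ups in children, and the terms linear in $t$ in Lemmas 5 and 6. An executed step costs $\tilde O(1)$ per incident channel and per block. By Claim 8 and (4), one input costs $\tilde O(W/p)$, including the initial and final converters. All inputs together cost $\tilde O(q^dW/p)=\tilde O(Wq^{d-1})$.

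*Amortized terms.* Each converter or one-step structure is called at most $(\Lambda+2)q^d$ times. In a station of $R$, the remaining term of Lemma 5 or 6 is therefore $\tilde O(w(R^+)q^{d-1})$. The sum over all stations and the two outer converters is $\tilde O(Wq^{d-1})$.

So the expected cost outside the children is at most $\Pi Wq^{d-1}$, where $\Pi=\tilde O(1)$ is the same for all modules. By (4), the weights $W_c$ of the children's input frames satisfy

$$\sum_cW_c\le(\Lambda+2)\,L\sum_Rw(R^+)\le\gamma W.$$

Each child has parameter $2p=2q/K\le q/2$, and there are no children when $q<K$. By induction on $\lfloor\log_2q\rfloor$, the total expected cost is at most $2\Pi Wq^{d-1}$, since

$$\Pi Wq^{d-1}+2\Pi\,\gamma W\Big(\frac{2q}K\Big)^{d-1}\le\Pi Wq^{d-1}\Big(1+\frac{4\gamma}K\Big)=2\Pi Wq^{d-1}.$$

The recursion has depth $O(\log n)$. This proves Proposition 7. ∎

## 4. Proof of Theorem 1

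Build $M_i=M(V,2^i,n^{1/d})$ for $0\le i\le i^*=\lceil\log_2n\rceil$. Each module will be called $n$ times. Since $w(V)=2m$, the total expected time is $\tilde O(mn^{1-1/d})$. The answers are always correct. Restarting whenever twice the expected-time bound is exceeded gives the time bound with high probability.

**Eccentricities.** For each $s$, start with $B=\{s\}$ and $r=0$. For $i=i^*,\dots,0$, compute $B'=N^{2^i}[B]$ using $M_i$. If $B'\neq V$, replace $B$ by $B'$ and add $2^i$ to $r$. At the end, $r$ is the largest radius with $N^r[s]\neq V$. So $s$ has eccentricity $r+1$. The diameter is the largest eccentricity.

**Distance oracle.** For every distinct input of every module, keep a *record*. It contains the wake times, the computed messages, and pointers to the child records used by each executed step. Given a record for $B$ and a vertex $v\in Z$ with $\mathrm{dist}(B,v)\le\tau$, we find $\mathrm{dist}(B,v)$ as follows.

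Let $R$ be the region of $v$, of scale $\delta$. Since $v$ lies in every $U_T$, the self-channel message at time $T$ contains $v$ exactly when $v\in X_T$. Binary search finds the least multiple $T$ of $\delta$ for which this holds. If $T=0$ or $\delta=1$, return $T$.

Otherwise, (W1) gives $T>e(R)$ and (W2) gives $T-\delta<e(R)+\Lambda\delta$. The step $(R,T)$ is not void, so it was executed. Since $v\notin X_{T-\sigma}$,

$$\mathrm{dist}(B,v)=T-\sigma+\mathrm{dist}(X_{T-\sigma},v).$$

The last term is at most $\sigma$. We obtain it recursively from the record of the child whose block contains $v$. A query takes time $\tilde O(1)$ at each of $O(\log n)$ levels. Starting from the record of $\{s\}$ in $M_{i^*}$ gives $\mathrm{dist}(s,v)$.

**Wiener index.** Give every module a fixed subset $C\subseteq Z$. For $M_{i^*}$ take $C=V$, and pass $C\cap Y_i$ to the child with block $Y_i$. With each record we compute

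$$\Phi=\sum_{j=0}^{\tau-1}|C\setminus X_j|.$$

For the record of $\{s\}$ in $M_{i^*}$, this equals $\sum_v\mathrm{dist}(s,v)$. We compute $\Phi$ region by region. Only regions $R$ meeting $C$ contribute, and they have no void steps.

- Suppose $\delta(R)=1$. Let the nodes of the self-channel frame store how many of their marked leaves belong to $C$. Then $|(C\cap R)\setminus X_j|$ can be read off at time 0 and at each executed step. It equals $|C\cap R|$ at steps before the window, and 0 after it.
- Suppose $\delta=\delta(R)\ge2$. As $T$ ranges over the positive multiples of $\min(2\delta,\tau)$ up to $\tau$, the intervals $[T-\sigma,T)$ partition $[0,\tau)$. An executed step contributes the sum of its children's values of $\Phi$. A step before the window contributes $\sigma|C\cap R|$, by (W1). A step after the window has $T-\sigma>e(R)+\Lambda\delta$ and contributes 0, by (W2).

The skipped steps are counted arithmetically, so the time bound is unchanged. ∎

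**Remark.** Even for dense graphs, an oracle of size $\tilde O(n^{2-1/d})$ can be built in polynomial time. Take $w\equiv1$, and perform the searches and one-step computations by brute force in temporary memory. Form each one-step output handle by toggling from the earlier output with the longest common prefix. Lemma 4 and the analysis in §3.6 then bound the memory retained.

## 5. Unit squares: proof of Theorem 2

Identify the squares with their centres, so that two vertices are adjacent when their $\ell_\infty$-distance is at most 1. These graphs have distance VC-dimension at most 4 [DKP24, CGL24].

We now put $w\equiv1$. The preceding proofs use only that the weights are positive integers for which (BFS) and Lemma 6 hold. Once we establish these two facts, the total time is $\tilde O(w(V)\,n^{3/4})=\tilde O(n^{7/4})$.

For (BFS), keep the unvisited points in a dynamic orthogonal range tree. Report and delete neighbours one at a time, and restore them after the search.

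For Lemma 6 we use a fingerprinted segment tree, as in [DKP24]. Their structure supports only insertions, whereas we also need deletions. Give each vertex $v$ an independent uniform value $\eta(v)\in\mathbb Z_2^{\lceil c\log n\rceil}$, for a large constant $c$. The *fingerprint* of a set is the sum of its values.

**Lemma 9.** *For $P\subseteq V$, one can build in time $\tilde O(|P|)$ a binary tree of depth $O(\log n)$ with leaf set $P$, and a fully persistent structure for a set $X\subseteq V$, initially empty. In worst-case time $\tilde O(1)$ it can insert or delete a point of $X$, or return the fingerprint of the points of $P\setminus N[X]$ below a given node.*

*Proof.* Split $P$ by the unit grid. We build a balanced tree for each nonempty cell, and join their roots by a balanced tree that stores sums. The square $x+[-1,1]^2$ meets $O(1)$ cells, so it suffices to treat one cell.

Order the points of the cell by abscissa. Replace their ordinates by distinct integer ranks $y_i$. Within the cell, a square of side 2 coincides with a quadrant. It therefore covers those points of a prefix or suffix that lie below a half-integer threshold (a *lower item*) or above one (an *upper item*).

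Store each item, in balanced search trees, at the $O(\log n)$ canonical nodes of its prefix or suffix. Let $a_\nu$ be the largest lower threshold stored at node $\nu$, and $b_\nu$ the smallest upper threshold. Their default values are $-\infty$ and $+\infty$. For a leaf $i$ below $\nu$, let $\alpha_\nu(i)$ be the maximum of $a_\mu$, and $\beta_\nu(i)$ the minimum of $b_\mu$, over the nodes $\mu$ on the path from $\nu$ to $i$. For half-integer or infinite $y$, define

$$g(\nu,y)=\sum\big\{\eta(i):i\text{ below }\nu,\ \ \alpha_\nu(i)<y_i<\min(\beta_\nu(i),y)\big\}.$$

Let $g^\circ$ be the same function with all upper items ignored. Node $\nu$ stores:

- the minima and maxima of $\alpha_\nu$ and $\beta_\nu$;
- $g(\nu,\infty)$, and the sum $\sum_\mu g(\mu,a_\nu)$ over the children $\mu$ of $\nu$;
- the same two values for $g^\circ$.

A static sorted array at $\nu$ gives $s(\nu,y)=\sum\{\eta(i):i\text{ below }\nu,\ y_i>y\}$.

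We have $g(\nu,-\infty)=0$. For finite $y$, we evaluate $g(\nu,y)$ by the following rules, and $g^\circ(\nu,y)$ likewise.

1. If $\alpha_\nu\ge y$ at all leaves, return 0.
2. If $\beta_\nu\le y$ at all leaves, return $g(\nu,\infty)$.
3. If $\alpha_\nu<y<\beta_\nu$ at all leaves, return $g^\circ(\nu,\infty)-s(\nu,y)$.
4. Otherwise $\nu$ is internal and $a_\nu<y<b_\nu$. Return $\sum_\mu g(\mu,y)-\sum_\mu g(\mu,a_\nu)$, computing the first sum recursively.

At the starting node, each of the leaf sets $\{\alpha_\nu\ge y\}$ and $\{\beta_\nu\le y\}$ is the union of a prefix and a suffix. In rule 4 we have $a_\nu<y<b_\nu$, so the corresponding sets at a child are restrictions of those at its parent. Rule 4 applies only if one of the two sets is neither empty nor everything. This happens at no more than four nodes per level, so an evaluation takes time $\tilde O(1)$.

An insertion or deletion affects only the canonical nodes and their ancestors, $O(\log n)$ nodes in all. Recompute these bottom-up, with path copying. Leaves are immediate. An internal node needs $O(1)$ evaluations at its children, because $g(\nu,\infty)$ equals $\sum_\mu(g(\mu,b_\nu)-g(\mu,a_\nu))$ if $a_\nu<b_\nu$, and 0 otherwise. The same holds for $g^\circ$ with $b_\nu=\infty$.

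For a query at $\nu$, let $a$ be the largest lower threshold and $b$ the smallest upper threshold at its proper ancestors. Return $g(\nu,b)-g(\nu,a)$ if $a<b$, and 0 otherwise. ∎

**Proof of Lemma 6 for unit squares with $w\equiv1$.** Assume for now that distinct sets that we compare have distinct fingerprints. Split $Z$ into $O(\log n)$ *layers*, where layer $j\ge0$ consists of the elements with $\prec$-rank in $[2^j,2^{j+1})$. Keep one structure from Lemma 9 for each layer.

Given a new input $X$, find the earlier input $X'$ with the longest common prefix, as in Lemma 5. Apply the changes $X\triangle X'$ to the versions stored for $X'$. By Lemma 4, this costs $\tilde O(t+|N[Z]|\,t^{1-1/d})$ in total. The new versions represent the output $N[X]\cap Z$ implicitly. It remains to obtain its handle.

Order $Z$ first by layer, and then by leaf order within each layer. By comparing fingerprints down the trees, we can find the first difference of two outputs in this order in time $\tilde O(1)$. We can also list all their differences in time $\tilde O(1)$ each. Keep the distinct outputs, with their handles, in a search tree sorted lexicographically in this order.

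For a new output, take the neighbour sharing the longer prefix with it. List their differences and toggle them in the neighbour's handle. The first input and the first output are built from the empty set.

To bound the number of toggles, let $\ell$ be the longest common prefix of the new output with any earlier output in the order $\prec$. Choose $j$ with $2^j\le\ell+1<2^{j+1}$. Some earlier output agrees with the new one on layers $0,\dots,j-1$, so the chosen neighbour does too. Their common prefix in the order $\prec$ therefore has length at least $2^j-1\ge\ell/2$. The outputs are traces on $Z$, so Lemma 4 bounds the expected total number of toggles by $\tilde O(|Z|\,t^{1-1/d})$. ∎

Finally, consider the ideal execution of the whole algorithm, in which every fingerprint comparison is replaced by the true comparison of the two sets. It is independent of $\eta$, and with high probability it performs $\tilde O(n^{7/4})$ operations. Each fingerprint comparison errs with probability at most $n^{-c}$. By a union bound, the real execution, stopped at this time bound, coincides with the ideal one with high probability. This proves Theorem 2. ∎
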